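\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{definition}
\newtheorem{dfn}[para]{Definition}
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}
\newenvironment{numequation}
{\refstepcounter{para}\begin{equation}\tag{\thepara}}{\end{equation}}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bD}{{\bf D}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frU}{{\mathfrak U}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sU}{{\mathscr U}}
\newcommand{\sV}{{\mathscr V}}
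\newcommand{\sX}{{\mathscr X}}
\newcommand{\sY}{{\mathscr Y}}
\newcommand{\wD}{\widehat{\mathcal D}}
\newcommand{\cotimes}{\mathbin{\hat{\otimes}}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Crys}{{\rm Crys}}
\newcommand{\Rep}{{\rm Rep}}
\newcommand{\Loc}{{\rm Loc}}
\newcommand{\JL}{{\rm JL}}
\newcommand{\LT}{{\rm LT}}
\newcommand{\Fl}{{\rm Fl}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Sheaves on the Drinfeld space]{Locally analytic representations of division algebras and sheaves on the Drinfeld space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field, let $G=\GL_n(F)$, and let $\bD$ be the central division algebra over $F$ of invariant $1/n$. We consider admissible locally analytic representations with a central character and with trivial infinitesimal character. We prove that those of $\bD^\times$ are dual to the coadmissible $G$-equivariant $\cD$-modules on the part of the flag variety of $G$ which lies over Drinfeld's space. This gives an exact Jacquet-Langlands functor from admissible representations of $G$ to admissible representations of $\bD^\times$. The functor is fully faithful, and preserves irreducibility, on representations which are smooth in the direction of one embedding of $F$. These include all smooth representations and, if $F\neq\bbQ_p$, all locally $F$-analytic ones. The main step is to show that the category of coadmissible equivariant $\cD$-modules on a space $X$ depends only on the v-stack $[X/G]$.
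\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\bbQ_p$ and let $n\geq 2$. Put $G=\GL_n(F)$, and let $G'=\bD^\times$ be the unit group of the central division algebra $\bD$ over $F$ of invariant $1/n$. We fix a field $L$ between $\bbQ_p$ and $F$ and regard both groups as locally $L$-analytic groups. Coefficients are taken in a field $E\supset F$ over which both groups split.

\vskip8pt

In this paper we construct a Jacquet-Langlands transfer for admissible locally analytic representations. It grows out of the work \cite{PSS} of D. Patel, T. Schmidt and M. Strauch, who embed the Bruhat-Tits building into the analytic flag variety and localize admissible representations on it. A representation cannot be recovered from the resulting sheaf. It can be recovered if one uses the entire flag variety (\cite{HPSS}, \cite{Ar1}), but this does not explain what the sheaves near the building describe. For $\GL_n$ we find that they describe the representations of the other group $G'$.

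\vskip8pt

To be precise, let $X_0$ and $X'$ be the rigid analytic flag varieties of $G$ and $G'$ over $E$. Each is a product with one factor for every $L$-embedding $\sigma:F\ra E$. Let $\sigma_0$ be the inclusion. A flag in the $\sigma_0$-factor of $X_0$ begins with a line, and we let
$$X\subset X_0$$
be the open subspace on which this line is contained in no $F$-rational hyperplane. Thus $X$ is the preimage of Drinfeld's space $\Omega\subset\bbP^{n-1}$. It is a $G$-stable neighbourhood of the building.

Fix a smooth character $\omega$ of $F^\times$. Let $\Rep(G)_\omega$ and $\Rep(G')_\omega$ be the categories of admissible locally analytic representations with central character $\omega$ and trivial infinitesimal character. Let $\cC_{X/G}$ be K. Ardakov's category of coadmissible $G$-equivariant $\cD$-modules on $X$, and let $\cC_{X/G,\omega}$ be the subcategory on which the centre acts by $\omega^{-1}$. Our first result (Thm. \ref{thm-JL}) is an equivalence of abelian categories
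$$\Rep(G')_\omega^{\rm op}\;\simeq\;\cC_{X/G,\omega}.$$
A representation of $G$ may be localized on $X_0$ and then restricted to $X$. We therefore obtain an exact functor
$$\JL:\Rep(G)_\omega\lra\Rep(G')_\omega .$$
It is defined on all admissible representations in question, whether or not they come from a Banach representation.

\vskip8pt

Our second result (Thm. \ref{thm-smooth}) concerns the representations $\pi$ on which the $\sigma_0$-factor of the Lie algebra acts trivially. On these $\JL$ is {\it fully faithful}, and it induces a {\it bijection between the closed subrepresentations} of $\pi$ and those of $\JL(\pi)$. In particular, it sends irreducible representations to irreducible representations, and non-isomorphic ones to non-isomorphic ones. We single out two cases.

The first is that of smooth representations. Let $\cO(\LT_\infty)$ be the union of the rings of functions on the finite levels of the Lubin-Tate tower. For every irreducible smooth representation $\pi$ of $G$ with a central character, the space
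$$\Hom_G(\pi,\cO(\LT_\infty))$$
is dual to a topologically irreducible admissible representation of $G'$, and this representation determines $\pi$ (Cor. \ref{cor-LT}). The classical correspondence involves only the discrete series, whereas here the whole smooth dual of $G$ appears.

The second case arises when $F\neq\bbQ_p$. The admissible locally $F$-analytic representations of $G$, with central and infinitesimal character as above, then form a full subcategory of the locally $\bbQ_p$-analytic representations of $G'$, and this subcategory is closed under subquotients (Cor. \ref{cor-Fan}).

\vskip8pt

The duality between the Drinfeld tower and the Lubin-Tate tower gives an isomorphism of v-stacks $[X/G]\simeq[X'/G']$. The main step (Thm. \ref{thm-main}) is a general statement: for smooth partially proper rigid spaces with actions of $p$-adic Lie groups, {\it any isomorphism of v-stacks $[X/G]\simeq[X'/G']$ induces an equivalence $\cC_{X/G}\simeq\cC_{X'/G'}$}.

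The difficulty is that the isomorphism is given by period maps which exist only on perfectoid covers, so that a $\cD$-module cannot be pulled back along them. They can, however, be approximated by holomorphic maps at finite level. On a Banach module with connection, Taylor's formula identifies the pull-backs along any two close approximations. This gives a transfer for inverse limits of Banach modules. It remains to see that the transfer respects the finiteness conditions in the definition of coadmissibility. For this we characterize coadmissible modules by a boundedness property and a compactness property (Prop. \ref{prop-criterion}), neither of which mentions a particular Fr\'echet-Stein algebra.

\vskip8pt

We now describe the earlier work. P. Scholze \cite{Sc1} constructed a Jacquet-Langlands functor for admissible mod $p$ and Banach representations. G. Dospinescu and J. E. Rodr\'iguez Camargo \cite{DRC} showed that the locally analytic vectors of the two towers agree, and defined a functor on solid locally analytic representations. Its cohomological amplitude is studied in \cite{Xi2}. The descent theorems for analytic de Rham stacks in \cite{ABLRS} yield the analogue of Thm. \ref{thm-main} for derived categories of arbitrary solid $\cD$-modules, with no finiteness condition. J. Taylor \cite{Ta} relates equivariant vector bundles with connection on $\Omega$ to smooth representations of $G'$, and the de Rham cohomologies of the two towers are compared in \cite{DN}. For $n=2$, representations of $G'$ arising from the Lubin-Tate tower or from Banach representations are studied in \cite{LSW}, \cite{Di} and \cite{Xi1}. To our knowledge the equivalence of the coadmissible categories, the resulting admissibility of the transfer, and the irreducibility and full faithfulness in arbitrary rank are new.

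Several ideas are borrowed. Pulling back along a map which is known only approximately is the mechanism of P. Berthelot's Frobenius pull-back \cite{Bt}. The approximation of perfectoid maps at finite level is used by A. Vezzani \cite{Ve}. The passage from compactness to finite generation is the argument of Cartan, Serre and Kiehl \cite{Ki}.

\vskip8pt

Some natural questions are not settled here. We treat only the trivial infinitesimal character. We do not prove that $\JL(\pi)$ is irreducible or zero for {\it every} irreducible $\pi$. We also do not compare $\JL$ with the functors of \cite{Sc1} and \cite{DRC}.

\vskip8pt

{\bf Notations.} The field $E$ is a finite extension of the completed maximal unramified extension of $F$ and contains all conjugates of $F$ over $L$. We let $\varpi$ be a uniformizer of $E$. Rigid spaces over $E$ are viewed as adic spaces and identified with their diamonds. All v-stacks and their morphisms are over ${\rm Spd}\,E$. Completed tensor products $\cotimes$ are Hausdorff. We write $\pi^\vee$ for the strong dual of $\pi$, and $D(H)$ for the algebra of $E$-valued locally $L$-analytic distributions on $H$. By \cite{ST}, the functor $\pi\mapsto\pi^\vee$ is an anti-equivalence from admissible representations to coadmissible modules.

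\section{Equivariant $\cD$-modules and crystals}

\subsection{Coadmissible equivariant $\cD$-modules}

\begin{para}
In sections 2 to 4 the letter $G$ denotes an arbitrary $p$-adic Lie group. It acts continuously, in the sense of \cite[Def. 3.1.8]{Ar1}, on a smooth separated rigid space $X$ over $E$. In particular, quasi-compact open subsets have open stabilizers.

An affinoid $U$ is called {\it framed} if it admits an \'etale map $z=(z_1,\dots,z_d):U\ra\bbA^d$. We write $\partial_i$ for the derivations dual to the $dz_i$. A {\it pair} $(U,H)$ consists of a framed affinoid open $U\subset X$ and a compact open subgroup $H\subset G$ which stabilizes $U$. A {\it morphism of pairs} $(U_1,H_1)\ra(U,H)$ is an element $g\in G$ with $gU_1\subset U$ and $gH_1g^{-1}\subset H$.
\end{para}

\begin{para}\label{para-Ardakov}
We recall what we need from \cite{Ar1}. A pair is {\it small} if the derivations of $\cO(U)$ contain an $H$-stable free Lie lattice $\cL$ over an $H$-stable formal model of $\cO(U)$. Every pair becomes small when $H$ is shrunk. To a small pair there is attached a Fr\'echet-Stein algebra
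$$\wD(U,H)=\varprojlim_r A_r,\qquad A_r=R_r\rtimes_{H_r}H .$$
Here $R_r$ is the $p$-adic completion of the enveloping algebra of $\varpi^r\cL$, with $p$ inverted. The $H_r$ form a decreasing sequence of open normal subgroups of $H$ with trivial intersection. Each $h\in H_r$ acts on $\cO(U)$ as the exponential of a small element of $\varpi^r\cL$, and $A_r$ is the quotient of the skew group ring $R_r\rtimes H$ in which $h$ is identified with this exponential. The Banach algebra $A_r$ is noetherian, and it is finite and free over $R_r$.

A coadmissible $\wD(U,H)$-module $M$ defines a sheaf on $U$. Its sections on a small pair $(U_1,H_1)$ with $U_1\subset U$ and $H_1\subset H$ are
\begin{numequation}\label{equ-loc}
\wD(U_1,H_1)\cotimes_{\wD(U,H_1)}M .
\end{numequation}
The category $\cC_{X/G}$ consists of the $G$-equivariant locally Fr\'echet $\cD$-modules which locally have this form. It is abelian, and its objects have this form on every small pair (\cite[Thm. B, Thm. 4.4.3]{Ar1}).
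\end{para}

\subsection{Banach and Fr\'echet crystals}

\begin{para}\label{para-Taylor}
Let $U$ be a framed affinoid. We let $\Crys(U)$ be the category of Banach $\cO(U)$-modules $N$ with an integrable connection for which the $\partial_i$ are bounded operators. Morphisms are continuous horizontal module maps. A morphism $f:V\ra U$ of framed affinoids gives a functor $f^*N=\cO(V)\cotimes_{\cO(U)}N$.

Fix affinoid generators of $\cO(U)$. Two morphisms $f,g:V\ra U$ are {\it $\delta$-close} if the two pull-backs of each generator differ by at most $\delta$ in the supremum norm. Here $V$ may also be an affinoid perfectoid space over $E$. For small $\delta$ the inverse function theorem gives
\begin{numequation}\label{equ-Taylor}
g^*a=\sum_\alpha\frac{(g^*z-f^*z)^\alpha}{\alpha!}\,f^*(\partial^\alpha a)\qquad(a\in\cO(U)).
\end{numequation}
Conversely, let $w\in\cO(V)^d$ be close to $f^*z$. Then this series, with $w$ in place of $g^*z$, defines a morphism $g$ which is close to $f$ and satisfies $g^*z=w$.

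Let $V$ be framed and $N\in\Crys(U)$. If $\delta$ is small in terms of $N$, the series
$$\varepsilon_{f,g}(1\otimes v)=\sum_\alpha\frac{(g^*z-f^*z)^\alpha}{\alpha!}\otimes\partial^\alpha v$$
converges and defines an isomorphism $\varepsilon_{f,g}:g^*N\ra f^*N$ in $\Crys(V)$. As for any integrable connection, these {\it Taylor isomorphisms} are independent of $z$ and natural in $N$. They are compatible with composing $f$ and $g$ with further morphisms on either side, and they satisfy $\varepsilon_{f,g}\varepsilon_{g,h}=\varepsilon_{f,h}$. Each of these assertions holds as soon as the morphisms involved are close enough.
\end{para}

\begin{dfn}
Let a compact $p$-adic Lie group $H$ act continuously on $U$. A {\it Banach crystal} on $(U,H)$ is an $H$-equivariant object $N$ of $\Crys(U)$ such that, for all $h$ in some open subgroup, the structure map $h^*N\ra N$ is the Taylor isomorphism $\varepsilon_{{\rm id},h}$. These form a category $\Crys(U,H)$. A {\it Fr\'echet crystal} on $(U,H)$ is a Fr\'echet module with connection and $H$-action of the form $M=\varprojlim_jM_j$, where $(M_j)$ is a sequence of Banach crystals whose transition maps have dense image.
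\end{dfn}

The maps $M\ra M_j$ have dense image, and every morphism from $M$ to a Banach crystal factors through some $M_j$. Hence Fr\'echet crystals form a full subcategory of the pro-category of $\Crys(U,H)$. In particular, a Fr\'echet crystal is determined by its morphisms to Banach crystals.

\begin{lemma}\label{lem-modules}
Let $(U,H)$ be a small pair. The Banach crystals on $(U,H)$ are exactly the Banach spaces which are continuous $A_r$-modules for some $r$.
\end{lemma}
\begin{proof}
For a derivation $\xi$ one has the formal identity
$$\exp(t\xi)=\sum_\alpha\frac{(\exp(t\xi)z-z)^\alpha}{\alpha!}\,\partial^\alpha$$
of power series in $t$ whose coefficients are differential operators. For fixed $r$ and small $\xi$ both sides converge in $R_r$ at $t=1$. Therefore small elements of $H$ act on a Banach $A_r$-module by Taylor isomorphisms.

Conversely, let $N$ be a Banach crystal. Choose a norm on $N$ for which the formal model of $\cO(U)$ acts by contractions. Then so does $\varpi^r\cL$ for large $r$, and $N$ is an $R_r$-module. After increasing $r$, the group $H_r$ acts by Taylor isomorphisms, that is, by exponentials. Thus $N$ is an $A_r$-module.
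\end{proof}

\begin{para}\label{para-adjoint}
Let $\iota:(U_1,H_1)\ra(U,H)$ be a morphism of pairs. The functor $\iota^*$ on Banach crystals has a right adjoint $\iota_*$. It is given by restricting scalars to $\cO(U)$ and inducing from the image of $H_1$ to $H$.

By the lemma, a coadmissible $\wD(U,H)$-module is a Fr\'echet crystal. For an arbitrary pair, we call a Fr\'echet crystal {\it coadmissible} if it is a coadmissible module after restriction to a small open subgroup. If $\cM\in\cC_{X/G}$, then $\cM(U)$ is a coadmissible crystal on every pair $(U,H)$. Indeed, one obtains a defining sequence from one for a small subgroup by taking the closures of the images of $\cM(U)$ in the induced crystals.

Let $\frU$ be a collection of pairs whose affinoids form an admissible covering of $X$, and which contains every pair admitting a morphism to one of its members. A {\it family} on $\frU$ consists of a Fr\'echet crystal $M(U,H)$ for each member, and of an isomorphism $\iota^*M(U,H)\simeq M(U_1,H_1)$ for each morphism $\iota$ between members. These isomorphisms must be compatible with composition, and for the endomorphisms of $(U,H)$ given by elements of $H$ they must be the given action.
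\end{para}

\begin{prop}\label{prop-families}
Taking sections is an equivalence from $\cC_{X/G}$ to the category of families of coadmissible crystals on $\frU$.
\end{prop}
\begin{proof}
Let $\iota$ be an inclusion of small pairs and let $N\in\Crys(U_1,H_1)$. By Lem. \ref{lem-modules}, the morphisms from (\ref{equ-loc}) to $N$ are the morphisms $M\ra\iota_*N$. Hence (\ref{equ-loc}) equals $\iota^*M$. A family of coadmissible crystals is thus the same as an equivariant presheaf on the affinoids in $\frU$ which has the form described in \ref{para-Ardakov}. Such a presheaf is a sheaf, and it extends uniquely to $X$.
\end{proof}

\subsection{A criterion for coadmissibility}

\begin{para}
A continuous map of Banach modules over a Banach algebra is {\it completely continuous} if it is a limit, in the operator norm, of maps which factor through finite free modules. We call a morphism $N_1\ra N$ of Banach crystals {\it compact} if there is a surjection $P\ra N_1$ of Banach $\cO(U)$-modules such that the composite $P\ra N$ is completely continuous. Compactness is preserved by composition with arbitrary morphisms on either side; on the source side one pulls back $P$.

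Consider the following two conditions on a Fr\'echet crystal $M=\varprojlim M_j$.
\begin{itemize}
\item[(B)] For every Banach crystal $N$ there is a $j$ such that all morphisms $M\ra N$ factor through $M_j$.
\item[(C)] For every $i$ there is a $j\geq i$ such that $M_j\ra M_i$ is compact.
\end{itemize}
They do not depend on the sequence $(M_j)$. They are also unchanged when $H$ is replaced by an open subgroup; for (B) this follows from \ref{para-adjoint}.
\end{para}

\begin{prop}\label{prop-criterion}
A Fr\'echet crystal on a pair is coadmissible if and only if it satisfies {\rm (B)} and {\rm (C)}.
\end{prop}
\begin{proof}
We may assume that the pair is small. Write $\wD=\wD(U,H)$.

Suppose $M$ is coadmissible, and take $M_r=A_r\otimes_{\wD}M$ as defining sequence. A Banach crystal $N$ is an $A_r$-module for some $r$, and then every morphism $M\ra N$ factors through $M_r$. This is (B). The map $R_{r+1}\ra R_r$ multiplies a basis monomial of degree $m$ by $\varpi^m$. It is therefore completely continuous as a map of left $\cO(U)$-modules, and so is $A_{r+1}\ra A_r$. Choose a surjection $A_{r+1}^k\ra M_{r+1}$. Its composite with $M_{r+1}\ra M_r$ factors through $A_{r+1}^k\ra A_r^k$. This gives (C).

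Conversely, assume (B) and (C), and fix $r$. Let $Q_j=A_r\cotimes_{\wD}M_j$, with its quotient norm. This is the universal Banach $A_r$-module receiving a morphism from $M_j$. The completed direct sum of all the $Q_j$ is again a Banach $A_r$-module. We apply (B) to it and find an $i$ such that all the maps $M\ra Q_j$ factor through $M_i$, and hence through $Q_i$. The image of $M$ generates a dense submodule of each $Q_j$. It follows that $Q_j\ra Q_i$ is an isomorphism for all $j\geq i$. Thus $M^{(r)}:=Q_i$ is universal for morphisms from $M$ to Banach $A_r$-modules.

By (C) there are $j\geq i$ and a surjection $P\ra M_j$ such that $P\ra M_i$ is completely continuous. The map
$$A_r\cotimes_{\cO(U)}P\lra Q_j\simeq Q_i$$
is surjective. It factors through $A_r\cotimes_{\cO(U)}M_i$, so it is also completely continuous over $A_r$. A surjection of Banach spaces stays surjective under small perturbations. Hence some map which factors through a finite free $A_r$-module is surjective onto $Q_i$, and $M^{(r)}$ is finitely generated.

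Finitely generated $A_r$-modules are complete, so the universal property gives $M^{(r)}=A_r\otimes_{A_{r+1}}M^{(r+1)}$. Finally, each map $M\ra M_j$ factors through some $M^{(r)}$, and each map $M\ra M^{(r)}$ factors through some $M_j$. Therefore $M=\varprojlim_rM^{(r)}$ is coadmissible.
\end{proof}

\section{Crystals on quotient stacks}

In this section we define the pull-back of crystals along morphisms of v-stacks which need not come from morphisms of rigid spaces.

\subsection{Perfectoid towers}

\begin{para}\label{para-towers}
A {\it tower} is a cofiltered system $(T_k)$ of framed affinoids with finite \'etale surjective transition maps. We write $T$ both for the system and for its limit as a diamond, and we put
$$\Crys(T)=\varinjlim_k\Crys(T_k).$$
The tower is {\it perfectoid} if the completion of $\varinjlim\cO(T_k)$ for the supremum norm is a perfectoid ring. In that case $T$ is affinoid perfectoid, and this completion is $\cO(T)$. We use three standard facts.
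\begin{itemize}
\item[(i)] Over every framed affinoid there is a perfectoid tower which is a torsor under a profinite group (\cite[Lem. 15.3]{Sc2}).
\item[(ii)] Finite \'etale covers of $T$ descend to some $T_k$. So do sections over $T$ of quasi-compact separated \'etale maps (\cite[Prop. 11.23]{Sc2}).
\item[(iii)] A torsor under a profinite group over a perfectoid tower is a perfectoid tower. This follows from (ii) and the almost purity theorem.
\end{itemize}
A {\it morphism} of perfectoid towers is an arbitrary morphism of the perfectoid spaces. It is not required to respect the systems.
\end{para}

\begin{lemma}\label{lem-approx}
Let $f:T\ra U$ be a morphism from a perfectoid tower to a framed affinoid, and let $\delta>0$. There are an index $k$ and a morphism $f_k:T_k\ra U$ whose composite with $T\ra T_k$ is $\delta$-close to $f$.
\end{lemma}
\begin{proof}
By density there are an index $l$ and a tuple $w\in\cO(T_l)^d$ as close to $f^*z$ as we like. The series (\ref{equ-Taylor}) gives a morphism $g:T\ra U$ which is $\delta$-close to $f$ and satisfies $g^*z=w$. It is a section over $T$ of the \'etale map $T_l\times_{w,\bbA^d,z}U\ra T_l$. By \ref{para-towers} (ii) it descends to some $T_k$.
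\end{proof}

\begin{prop}\label{prop-functor}
The categories $\Crys(T)$ are pseudofunctorial for all morphisms of perfectoid towers. For a morphism of the underlying systems one obtains the usual pull-back.
\end{prop}
\begin{proof}
Let $f:T\ra T'$ be a morphism and let $N\in\Crys(T'_l)$. Choose an approximation $f_k:T_k\ra T'_l$ to the composite $T\ra T'_l$ which is close enough for $N$, and put $f^*N=f_k^*N$. Two such approximations are close to each other on a common level, because $T\ra T_k$ is surjective. The corresponding pull-backs are identified by a Taylor isomorphism, and these identifications are transitive and natural in $N$.

A morphism of affinoids takes sufficiently close maps to close maps. Hence an approximation to $T\ra T'_{l'}$, for $l'\geq l$, yields one to $T\ra T'_l$. This shows that $f^*$ is defined on $\Crys(T')$. For the same reason, an approximation to $g:T'\ra T''$, composed with a sufficiently good approximation to $f$, approximates $gf$. This gives an isomorphism $f^*g^*\simeq(gf)^*$.

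Every identification used here is a Taylor isomorphism between the pull-backs of one crystal along two close maps. The required coherence therefore follows from the properties listed in \ref{para-Taylor}. For the last assertion, a morphism of systems is its own approximation.
\end{proof}

\subsection{Pull-back along morphisms of charts}

\begin{para}
For a v-stack $\sY$ we put
$$\Crys(\sY)=\varprojlim_{T\ra\sY}\Crys(T),$$
where $T$ runs through the perfectoid towers mapping to $\sY$. An object thus consists of a crystal on each such $T$, together with transitive pull-back isomorphisms. By construction $\Crys(\sY)$ is pseudofunctorial in $\sY$.

A {\it chart} is a quotient stack $[U/H]$, where $U$ is a framed affinoid and $H$ is a compact $p$-adic Lie group acting continuously on $U$. A morphism of charts is an arbitrary morphism of v-stacks.
\end{para}

\begin{prop}\label{prop-chart}
There is a canonical equivalence $\Crys([U/H])\simeq\Crys(U,H)$.
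\end{prop}
\begin{proof}
Let first $T'\ra T$ be a torsor of towers under a profinite group $\Gamma$. By \ref{para-towers} (ii) we may index the systems so that the projection and the action $\Gamma\times T'\ra T'$ are morphisms of systems. Objects, descent data and the identities between them are then defined at finite levels. There they are governed by Galois descent for modules along finite \'etale covers. Hence $\Crys(T)$ is the category of descent data in $\Crys(T')$.

By \ref{para-towers} (iii) it follows that $\sY\mapsto\Crys(\sY)$ satisfies descent along every torsor of v-stacks under a profinite group. Choose a perfectoid torsor over $U$ as in \ref{para-towers} (i). Descending from it and from its base changes, we see that for the towers $U$, $H\times U$ and $H\times H\times U$ the two definitions of $\Crys$ agree.

Now apply descent to $U\ra[U/H]$. An object of $\Crys([U/H])$ is an object $N\in\Crys(U)$ together with an isomorphism between its two pull-backs to $H\times U$ which satisfies the cocycle condition. The action map is approximated by the maps $(h,x)\mapsto h_0x$, where $h_0$ is a chosen representative for the coset of $h$ modulo a small open subgroup. A descent datum therefore consists of isomorphisms $\theta_h:h^*N\ra N$ which satisfy the cocycle condition, and for which $\theta_h=\theta_{h_0}\varepsilon_{h_0,h}$ whenever $h$ is close to $h_0$. This is the structure of a Banach crystal on $(U,H)$.
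\end{proof}

\begin{cor}\label{cor-pullback}
A morphism of charts $c:[U'/H']\ra[U/H]$ induces, pseudofunctorially in $c$, a functor $c^*$ on Banach crystals and on Fr\'echet crystals. It preserves condition {\rm (C)}.
\end{cor}
\begin{proof}
For Banach crystals this is the proposition. Let $u:N_1\ra N$ be a morphism of Banach crystals on $(U,H)$. There is a perfectoid tower over $U'$ on which $c$ lifts to a morphism to $U$. By construction we thus find a finite \'etale cover $q:V\ra U'$ and a morphism of affinoids $\varphi:V\ra U$ such that $q^*c^*u$ is isomorphic to $\varphi^*u$. The normalized trace of $q$ exhibits $c^*u$ as a retract of $\varphi^*u$ in the category of maps of $\cO(U')$-modules.

If $u$ has dense image, then so has $\varphi^*u$, and hence so has $c^*u$. We may therefore put $c^*(\varprojlim M_j)=\varprojlim c^*M_j$.

Suppose $u$ is compact, by means of $P\ra N_1$. The composite
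$$\cO(V)\cotimes_{\cO(U)}P\lra\varphi^*N_1\lra c^*N_1$$
is surjective. The induced map to $\varphi^*N$ is completely continuous over $\cO(V)$. It is so over $\cO(U')$ as well, since $\cO(V)$ is finite and projective over $\cO(U')$. Composing with the trace, we see that $c^*u$ is compact.
\end{proof}

\section{Independence of the presentation}

Let $X$ and $X'$ be smooth partially proper rigid spaces over $E$ with continuous actions of $p$-adic Lie groups $G$ and $G'$. We fix an isomorphism of v-stacks and write
$$\sX=[X/G]\simeq[X'/G'].$$
A pair $(U,H)$ of either space gives a chart $\sU=[U/H]$ with a map to $\sX$. We use the same letter for the pair and for the chart.

\subsection{Comparison of the two systems of pairs}

\begin{para}
For two pairs of $X$ one has
\begin{numequation}\label{equ-fibre}
\sU_1\times_\sX\sU_2=\coprod_{g\in H_1\backslash G/H_2}\big[(U_1\cap gU_2)/(H_1\cap gH_2g^{-1})\big].
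\end{numequation}
Since $X$ is separated, this is a disjoint union of pairs of $X$. Both projections are given on each term by morphisms of pairs.

We say that a morphism $v:\sV\ra\sX$ from a chart is {\it adapted to $X$} if it factors as $\sV\stackrel{c}{\ra}\sU\ra\sX$ for some pair $\sU$ of $X$.
\end{para}

\begin{lemma}\label{lem-independent}
Let $\cM\in\cC_{X/G}$, and let $v$ be adapted to $X$. Up to canonical isomorphism, the Fr\'echet crystal $v^*\cM:=c^*\cM(U)$ does not depend on the factorization. For any morphism of charts $a:\sV_1\ra\sV$ one has $(va)^*\cM=a^*v^*\cM$.
\end{lemma}
\begin{proof}
Two factorizations define a map from $\sV$ to (\ref{equ-fibre}). As $\sV$ is quasi-compact, it is a finite disjoint union of charts, each of which maps to a single term. On such a piece both pull-backs are identified with the pull-back of $\cM(U_1\cap gU_2)$, by Prop. \ref{prop-families}. The same argument with a triple fibre product shows that these identifications are transitive. The last assertion is part of Cor. \ref{cor-pullback}.
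\end{proof}

\begin{para}
The diamond $\tilde X=X\times_\sX X'$ carries an action of $G\times G'$. It is a $G$-torsor over $X'$ and a $G'$-torsor over $X$. Let $\tilde x\in\tilde X$ be a point of rank one, with images $x\in X$ and $x'\in X'$. Let $I\subset G$ and $I'\subset G'$ be the stabilizers of $\tilde x$. The fibre of $\tilde X$ over $x'$ is classified by a continuous homomorphism from the Galois group of the completed residue field of $x'$ to $G$. For a suitable base point, $I$ is the image of this homomorphism. Thus $I$ is compact, and it fixes $x$. The same holds for $I'$ and $x'$.

A pair $(U,H)$ of $X$ is {\it centred at $\tilde x$} if $U$ is a neighbourhood of $x$ in the Berkovich space and $I\subset H$. We define pairs of $X'$ centred at $\tilde x$ symmetrically.

Such pairs exist. A framed affinoid neighbourhood of $x$ has only finitely many $I$-translates, and we let $U$ be their intersection. The stabilizer of $U$ is open and contains the compact group $I$. It therefore contains a compact open subgroup $H\supset I$.
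\end{para}

\begin{lemma}\label{lem-local}
For every pair $\sU$ of $X$ centred at $\tilde x$ there are a pair $\sU'$ of $X'$ centred at $\tilde x$ and a morphism $\sU'\ra\sU$ over $\sX$. The same holds with $X$ and $X'$ interchanged.
\end{lemma}
\begin{proof}
Let $U^\circ$ be the Berkovich interior of $U$, and put $Z=X'\times_\sX[U^\circ/H]$. This is a partially proper open subspace of $\tilde X/H$. Pro-\'etale locally on $X'$, the space $\tilde X/H$ is a disjoint union of copies of the base. Hence $Z$ is a rigid space which is \'etale and partially proper over $X'$ (\cite[Lem. 15.6]{Sc2}).

Let $y\in Z$ be the image of $\tilde x$. Since $I\subset H$, the points $y$ and $x'$ have the same completed residue field. By \cite[Thm. 3.4.1]{Be}, an affinoid neighbourhood of $y$ maps isomorphically onto a framed affinoid neighbourhood of $x'$.

The group $G'$ acts continuously on $Z$, and $I'$ fixes $y$. As above we may shrink the neighbourhood of $y$ so that it is stable under a compact open subgroup $H'\supset I'$. Let $U'$ be its image in $X'$. The resulting $H'$-equivariant section $U'\ra Z$ is a morphism $[U'/H']\ra[U/H]$ over $\sX$.
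\end{proof}

\subsection{The equivalence}

\begin{thm}\label{thm-main}
An isomorphism of v-stacks $[X/G]\simeq[X'/G']$ induces an equivalence of abelian categories
$$\Phi:\cC_{X/G}\stackrel{\simeq}{\lra}\cC_{X'/G'} .$$
\end{thm}
\begin{proof}
Let $\frU'$ be the collection of those pairs $\sU'_1$ of $X'$ for which there is a chain of morphisms over $\sX$
$$\sU'_1\stackrel{a}{\lra}\sU_1\stackrel{b}{\lra}\sU'\lra\sU,$$
where $\sU_1$ and $\sU$ are pairs of $X$ and $\sU'$ is a pair of $X'$. Apply Lem. \ref{lem-local} three times. It shows that every point of rank one of $X'$ has a Berkovich neighbourhood which occurs in $\frU'$. So $\frU'$ is a collection as in \ref{para-adjoint}.

Let $\cM\in\cC_{X/G}$. For each member of $\frU'$, the structure map $v$ to $\sX$ is adapted to $X$. By Lem. \ref{lem-independent}, the crystals $v^*\cM$ form a family on $\frU'$. We claim that they are coadmissible.

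Fix a chain as above. Let $M'$ and $M'_1$ be the pull-backs of $\cM$ to $\sU'$ and $\sU'_1$, and put $\iota=ba$. By Lem. \ref{lem-independent},
$$b^*M'=\cM(U_1),\qquad M'_1=a^*\cM(U_1)=\iota^*M' .$$
The crystal $\cM(U_1)=\varprojlim M_j$ satisfies (B) and (C). Hence $M'_1=\varprojlim a^*M_j$ satisfies (C), by Cor. \ref{cor-pullback}.

It remains to verify (B). We may replace $U'_1$ by a connected component and $H'_1$ by an open subgroup. Formula (\ref{equ-fibre}) for $X'$ then shows that $\iota$ is a morphism of pairs, so $\iota^*$ has the right adjoint $\iota_*$. Let $N$ be a Banach crystal on $\sU'_1$. Any morphism $u:M'_1\ra N$ corresponds to a morphism $\tilde u:M'\ra\iota_*N$, and $u$ is the composite
$$a^*\cM(U_1)\xrightarrow{\;a^*b^*\tilde u\;}\iota^*\iota_*N\lra N .$$
The target of $b^*\tilde u$ is the Banach crystal $b^*\iota_*N$ on $\sU_1$, which does not depend on $u$. By (B) for $\cM(U_1)$ there is a $j$, independent of $u$, such that $b^*\tilde u$ factors through $M_j$. Then $u$ factors through $a^*M_j$. This proves (B).

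The claim now follows from Prop. \ref{prop-criterion}. By Prop. \ref{prop-families} the family defines an object $\Phi(\cM)$ of $\cC_{X'/G'}$, functorially in $\cM$.

Interchanging the two presentations gives a functor $\Phi'$ in the opposite direction. Let $\sU_2$ be a pair of $X$ with a morphism $e:\sU_2\ra\sU'_1$ over $\sX$ to a member of $\frU'$. Such pairs cover $X$, by four applications of Lem. \ref{lem-local}. By Lem. \ref{lem-independent}, applied to both presentations,
$$(\Phi'\Phi\cM)(U_2)=e^*\big((\Phi\cM)(U'_1)\big)=\cM(U_2).$$
These identifications are independent of $e$ and compatible with morphisms of pairs. Thus $\Phi'\Phi\simeq{\rm id}$ by Prop. \ref{prop-families}. By symmetry $\Phi\Phi'\simeq{\rm id}$.
\end{proof}

\begin{para}\label{para-centre}
A central element of $G$ which acts trivially on $X$ defines an automorphism of the identity of $\sX$. Suppose the same automorphism is defined by a central element of $G'$ which acts trivially on $X'$. Since $v^*\cM$ is functorial for $2$-isomorphisms of $v$, the functor $\Phi$ intertwines the actions of these two elements.
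\end{para}

\section{From representations of $\GL_n(F)$ to representations of $\bD^\times$}

From now on $G=\GL_n(F)$ and $G'=\bD^\times$, and the notation is that of the introduction.

\subsection{The stack of modifications}

\begin{para}
Let $S$ be a perfectoid space over $E$. The Fargues-Fontaine curve attached to $F$ and the tilt of $S$ carries disjoint divisors $\infty_\sigma\simeq S$, one for each $L$-embedding $\sigma:F\ra E$. Together they form the preimage of the usual divisor on the curve attached to $L$. The bundle $\cO(1/n)$ has automorphism group $G'$. Its fibre at $\infty_\sigma$ is $W_\sigma\otimes_E\cO_S$, where $W_\sigma$ is an $E$-vector space with $\End(W_\sigma)=\bD\otimes_{F,\sigma}E$. Put $V_\sigma=F^n\otimes_{F,\sigma}E$. Then
$$X_0=\prod_\sigma\Fl(V_\sigma),\qquad X'=\prod_\sigma\Fl(W_\sigma).$$

Let $\sX$ be the v-stack which classifies the following data:
\begin{itemize}
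\item[(a)] vector bundles $\cE_0$ and $\cE_1$ on the curve, isomorphic at all geometric points of $S$ to $\cO^n$ and to $\cO(1/n)$ respectively;
\item[(b)] an injection $\alpha:\cE_0\ra\cE_1$ whose cokernel is a line bundle on $\infty_{\sigma_0}$;
\item[(c)] for each $\sigma$, a full flag in the image of the restriction of $\alpha$ to $\infty_\sigma$.
\end{itemize}
The image in (c) has rank $n-1$ for $\sigma=\sigma_0$, and rank $n$ otherwise. The next result is the duality of Faltings and Fargues, in the form given in \cite[\S7]{SW}, with flags added.
\end{para}

\begin{prop}\label{prop-duality}
There are isomorphisms $[X/G]\simeq\sX\simeq[X'/G']$. The centres $F^\times$ of the two groups induce the same automorphisms of the identity of $\sX$.
\end{prop}
\begin{proof}
The trivializations of $\cE_0$ form a $G$-torsor over $\sX$, and the isomorphisms $\cE_1\simeq\cO(1/n)$ form a $G'$-torsor (\cite[Thm. III.2.4, Thm. III.4.5]{FS}). We identify the total spaces, using the classification of vector bundles at geometric points (\cite[Thm. II.2.14]{FS}).

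If $\cE_0$ is trivialized, then $\alpha$ is determined by its kernel at $\infty_{\sigma_0}$, which is a line $\ell$ in $V_{\sigma_0}\otimes\cO_S$. The modified bundle has rank $n$ and degree $1$. It is isomorphic to $\cO(1/n)$ if and only if it has no proper subbundle of positive degree. Such a subbundle meets $\cE_0$ in a subbundle of degree at least $0$, hence in $A\otimes\cO$ for a subspace $A\subset F^n$. Its degree is positive exactly when $\ell$ lies in the span of $A$. The condition on $\ell$ is therefore $\ell\in\Omega$. The flags in (c) are flags in $(V_{\sigma_0}\otimes\cO_S)/\ell$ and in the other $V_\sigma\otimes\cO_S$. So the total space is $X$.

If $\cE_1$ is identified with $\cO(1/n)$, then $\alpha$ is determined by its image at $\infty_{\sigma_0}$, which is a hyperplane in $W_{\sigma_0}\otimes\cO_S$. For any hyperplane the corresponding subsheaf has degree $0$. Its proper subbundles have slope less than $1/n$, hence degree at most $0$. It is thus semistable, and so trivial at geometric points. Adding the flags, we find that the total space is $X'$.

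In both presentations an element of $F^\times$ acts as the same scalar on $\cE_0$ and on $\cE_1$.
\end{proof}

\subsection{The Jacquet-Langlands functor}

\begin{para}\label{para-BB}
We use the following localization theorem (\cite[Thm. C]{Ar1}). Let $G_1$ be an open subgroup of the group of $L$-points of an algebraic group which becomes connected, split and semisimple over $E$. Let $X_1$ be its flag variety over $E$. Then there is an equivalence $\Loc$ from the coadmissible $D(G_1)$-modules with trivial infinitesimal character to $\cC_{X_1/G_1}$. Its inverse is the functor of global sections, and on small pairs one has
$$\Loc(M)(U)=\wD(U,H)\cotimes_{D(H)}M .$$

We apply this to the derived groups of $G$ and $G'$. The product of the derived group and the centre is open. On the objects we consider, the centre acts by a smooth character. Coadmissibility of modules and of sheaves can therefore be tested on the derived group. The action of the remaining elements is carried along by the naturality of $\Loc$. Hence $\pi\mapsto\Loc(\pi^\vee)$ gives anti-equivalences
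$$\Rep(G)_\omega\lra\cC_{X_0/G,\omega},\qquad\Rep(G')_\omega\lra\cC_{X'/G',\omega}.$$
\end{para}

\begin{thm}\label{thm-JL}
\begin{itemize}
\item[(i)] The functor $\cM\mapsto\Gamma(X',\Phi\cM)^\vee$ is an anti-equivalence from $\cC_{X/G,\omega}$ to $\Rep(G')_\omega$.
\item[(ii)] The formula
$$\JL(\pi)=\Gamma\big(X',\Phi(\Loc(\pi^\vee)|_X)\big)^\vee$$
defines an exact functor $\JL:\Rep(G)_\omega\ra\Rep(G')_\omega$. One has $\JL(\pi)=0$ if and only if $\Loc(\pi^\vee)$ vanishes on $X$.
\end{itemize}
\end{thm}
\begin{proof}
The spaces $X$ and $X'$ are smooth and partially proper. By Prop. \ref{prop-duality}, Thm. \ref{thm-main} and \ref{para-centre}, the functor $\Phi$ is an equivalence $\cC_{X/G,\omega}\simeq\cC_{X'/G',\omega}$. Together with \ref{para-BB} this proves (i). Restriction from $X_0$ to $X$ is exact, and (ii) follows.
\end{proof}

\section{Partially smooth representations}

Write $Lie(G)\otimes_LE=\bigoplus_\sigma\frg_\sigma$. A representation is called {\it $\sigma_0$-smooth} if $\frg_{\sigma_0}$ acts trivially on it. We will see that the localization of such a representation is constant along the $\sigma_0$-factor of $X_0$. Since Drinfeld's space is connected, nothing is then lost by restricting to $X$.

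\subsection{Submodules of constant crystals}

\begin{para}\label{para-Quillen}
An {\it affinoid enveloping algebra} is the $p$-adic completion, with $p$ inverted, of the enveloping algebra of a Lie algebra which is free of finite rank over the integers of $E$. It is a noetherian Banach algebra. By Quillen's lemma in the form proved by Ardakov and Wadsley (\cite[Thm. D and \S8]{AW}), every endomorphism of a simple module over such an algebra is algebraic over $E$.

Affinoid algebras are quotients of affinoid enveloping algebras. If $U$ is a closed polydisc and $\cL$ is spanned by the coordinate derivations, then the algebras $R_r$ of \ref{para-Ardakov} are also such quotients, for a Heisenberg Lie algebra.
\end{para}

\begin{lemma}\label{lem-constant}
Let $U$ be a geometrically connected framed affinoid with a point $y_0\in U(E)$. Let $R$ be a quotient of an affinoid enveloping algebra, and let $B$ be a finitely generated $R$-module. Let $N\subset\cO(U)\cotimes_EB$ be a closed subspace which is stable under $\cO(U)$, the $\partial_i$ and $R$. Then
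$$N=\cO(U)\cotimes_EB',$$
where $B'\subset B$ is the set of values at $y_0$ of the elements of $N$.
\end{lemma}
\begin{proof}
The set $B'$ is an $R$-submodule of $B$, so it is closed. Let $f\in N$. All derivatives of $f$ at $y_0$ lie in $B'$. The image of $f$ in $\cO(U)\cotimes(B/B')$ thus has zero Taylor series at $y_0$. It vanishes, by the identity theorem applied after composition with continuous linear forms on $B/B'$. Therefore $N\subset\cO(U)\cotimes B'$.

Let $y$ be any classical point of $U$, with residue field $E'$, and let $N(y)\subset E'\otimes B$ be the image of $N$. The same argument over $E'$ shows that $E'\otimes N\subset\cO(U)\cotimes N(y)$. Evaluating at $y_0$ gives $E'\otimes B'\subset N(y)$. Hence the module
$$Q=(\cO(U)\cotimes B')/N$$
satisfies $Q=\mathfrak mQ$ for every maximal ideal $\mathfrak m$ of $\cO(U)$.

Now $Q$ is finitely generated over $\cO(U)\cotimes R$, which is a quotient of an affinoid enveloping algebra and in which $\cO(U)$ is central. If $Q\neq0$, it has a simple quotient. By \ref{para-Quillen} the image of $\cO(U)$ in the endomorphism ring of this quotient is a domain which is algebraic over $E$, and so is a field. The simple quotient is then killed by a maximal ideal of $\cO(U)$. This is a contradiction, so $Q=0$.
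\end{proof}

\subsection{Full faithfulness and irreducibility}

\begin{para}\label{para-shape}
Write $X_0=Y_0\times Y_1$ with $Y_0=\Fl(V_{\sigma_0})$. If $L=F$, then $Y_1$ is a point. We have $X=Y_0^\circ\times Y_1$, where $Y_0^\circ$ is the preimage of $\Omega$. Let $\pi\in\Rep(G)_\omega$ be $\sigma_0$-smooth, and put $M=\pi^\vee$ and $\cM=\Loc(M)$.

Let $U_0\subset Y_0$ and $U_1\subset Y_1$ be framed affinoids. Let $H$ be a sufficiently small open subgroup of the derived group of $G$. The morphisms from $\cM(U_0\times U_1)$ to a Banach crystal $N$ are the continuous $H$-equivariant maps $M\ra N$.

Let $A_r$ be the algebras attached to $(U_1,H)$. The map $H\ra A_r^\times$ is locally $L$-analytic, since it is given near $1$ by exponential series. It therefore extends continuously to $D(H)$. Put
$$B_r=A_r\otimes_{D(H)}M,\qquad B(U_1)=\varprojlim_rB_r .$$
Each $B_r$ is finitely generated over $A_r$, because $M$ is coadmissible. The morphisms from $B(U_1)$ to a Banach crystal on $(U_1,H)$ are again the continuous $H$-equivariant maps from $M$.

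The Lie algebra acts on $N$ through the connection. Moreover, $\frg_{\sigma_0}$ kills $M$ and generates the tangent sheaf of $Y_0$. So every equivariant map $M\ra N$ takes values in the vectors which are horizontal along $U_0$. These form a Banach crystal on $(U_1,H)$. Comparing universal properties we get
\begin{numequation}\label{equ-shape}
\cM(U_0\times U_1)=\cO(U_0)\cotimes_EB(U_1).
\end{numequation}
For geometrically connected $U_0$, the space $B(U_1)$ consists of the sections which are horizontal along $U_0$. In particular it does not depend on $H$.

A closed submodule $B'\subset B(U_1)$ which is stable under some small $H$ defines a coadmissible subsheaf of the restriction of $\cM$ to $Y_0\times U_1$. Its sections on $U_0\times U_1$ are $\cO(U_0)\cotimes B'$. We call such subsheaves {\it constant}. A constant subsheaf stays constant when $U_1$ is shrunk, and when it is translated by an element of $G$. It is determined by its restriction to $Y_0^\circ\times U_1$.
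\end{para}

\begin{prop}\label{prop-extend}
Let $\pi$ be $\sigma_0$-smooth. Every subobject $\cK$ of $\cM|_X$ in $\cC_{X/G}$ is the restriction of a subobject of $\cM$ in $\cC_{X_0/G}$.
\end{prop}
\begin{proof}
We first cover $Y_0^\circ$ by geometrically connected framed affinoids $U_0$ which all contain one rational point $y_0$. The space $\Omega$ is connected and has $E$-rational points. It is thus exhausted by connected affinoids through one rational point. It lies in an affine space over which the flag bundle $Y_0^\circ\ra\Omega$ is trivial. The fibre is covered by its standard unit polydiscs, and these have a common rational point because the residue field of $E$ is infinite. We take the products.

Let $U_1$ be one of the standard unit polydiscs covering $Y_1$. The closure of the image of $\cK(U_0\times U_1)$ in $\cO(U_0)\cotimes B_r$ satisfies the hypotheses of Lem. \ref{lem-constant}, with $R=R_r$. The subspace $\cK(U_0\times U_1)$ of (\ref{equ-shape}) is closed, so it is the inverse limit of these closures. Hence
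$$\cK(U_0\times U_1)=\cO(U_0)\cotimes B',$$
where $B'\subset B(U_1)$ is the closure of the set of values at $y_0$ of the sections of $\cK$.

The space $B'$ does not change if $U_0$ is replaced by a smaller affinoid containing $y_0$. Indeed, the sections of $\cK$ on the smaller affinoid are topologically generated by restrictions. So $B'$ is independent of $U_0$. It consists of the sections of $\cK$ on $Y_0^\circ\times U_1$ which are horizontal along $Y_0^\circ$, and it is therefore a closed submodule stable under $H$. It defines a constant subsheaf $\cK_{U_1}$ on $Y_0\times U_1$ which extends $\cK$.

Let $U_2$ be another standard polydisc and let $g\in G$. On $Y_0\times(U_1\cap gU_2)$ the subsheaves $\cK_{U_1}$ and $g\cK_{U_2}$ are both constant. Over $Y_0^\circ$ they both agree with $\cK$. Hence they are equal. Taking $g=1$ we see that the $\cK_{U_1}$ glue to a coadmissible subsheaf of $\cM$. Taking $g$ arbitrary we see that this subsheaf is $G$-stable.
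\end{proof}

\begin{thm}\label{thm-smooth}
The functor $\JL$ is fully faithful on the $\sigma_0$-smooth representations in $\Rep(G)_\omega$. For such a representation $\pi$, it induces a bijection between the closed $G$-subrepresentations of $\pi$ and the closed $G'$-subrepresentations of $\JL(\pi)$. In particular, $\pi$ is topologically irreducible if and only if $\JL(\pi)$ is.
\end{thm}
\begin{proof}
The $\sigma_0$-smooth representations are stable under subquotients and finite direct sums. If $\pi$ is $\sigma_0$-smooth and $\JL(\pi)=0$, then all the spaces $B(U_1)$ vanish by (\ref{equ-shape}), and so $\pi=0$. Since $\JL$ is exact, it is therefore faithful on these representations.

For the same reason it is injective on subobjects. If $\pi_1,\pi_2\subset\pi$ have the same image, then $\JL$ kills $(\pi_1+\pi_2)/\pi_i$ for $i=1,2$, and so $\pi_1=\pi_2$. It is surjective on subobjects by Prop. \ref{prop-extend}, Thm. \ref{thm-JL} (i) and \ref{para-BB}. The subobjects of an admissible representation are its closed subrepresentations.

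Finally, let $\pi_1$ and $\pi_2$ be $\sigma_0$-smooth, and let $u:\JL(\pi_1)\ra\JL(\pi_2)$ be a morphism. Its graph equals $\JL(\pi_3)$ for a closed subrepresentation $\pi_3\subset\pi_1\oplus\pi_2$. The kernel and cokernel of the projection $\pi_3\ra\pi_1$ are killed by $\JL$, so they vanish. Thus $\pi_3$ is the graph of a morphism $\pi_1\ra\pi_2$, and this morphism induces $u$.
\end{proof}

\section{Three classes of examples}

\subsection{Smooth representations and the Lubin-Tate tower}

\begin{para}
Let $L=F$. The $\sigma_0$-smooth representations are then the smooth ones. Consider the space of injections $\alpha:\cO^n\ra\cO(1/n)$ as in the definition of $\sX$. Its quotient by a compact open subgroup $K\subset G$ is the Lubin-Tate space $\LT_K$ of level $K$ over $E$, with all its components (\cite[\S7]{SW}). We put $\cO(\LT_\infty)=\varinjlim_K\cO(\LT_K)$.
\end{para}

\begin{cor}\label{cor-LT}
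Let $\pi$ be an admissible smooth representation of $G$ over $E$ with a central character. Then
$$\JL(\pi)^\vee=\Hom_G(\pi,\cO(\LT_\infty)).$$
If $\pi$ is irreducible, this space is dual to a topologically irreducible admissible locally $F$-analytic representation of $\bD^\times$. Non-isomorphic representations $\pi$ give non-isomorphic representations of $\bD^\times$.
\end{cor}
\begin{proof}
By Thm. \ref{thm-smooth} only the formula needs proof. Put $\cM=\Loc(\pi^\vee)$, and let $(U,H)$ be a pair of $X$. By (\ref{equ-shape}) we have $\cM(U)=\varprojlim_K\cO(U)\otimes(\pi^K)^\vee$, where $K$ runs through the open normal subgroups of $H$. The $K$-th term is the pull-back of $(\pi^K)^\vee$ along the morphism of charts $[U/H]\ra[{\rm Spd}\,E/(H/K)]$.

Let $c:[U'/H']\ra[U/H]$ be a morphism over $\sX$ from a pair of $X'$. It corresponds to a reduction $\tilde U\ra U'$ of the $G$-torsor $\tilde X|_{U'}$ to $H$. By transitivity of pull-back, the $K$-th term of $c^*\cM(U)$ is the vector bundle associated with $(\pi^K)^\vee$ and the finite \'etale torsor $\tilde U/K$. Passing to the limit and using Frobenius reciprocity, we obtain
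$$c^*\cM(U)=\Hom_H\big(\pi,\varinjlim_K\cO(\tilde U/K)\big)=\Hom_G\big(\pi,\varinjlim_K\cO(\tilde X|_{U'}/K)\big).$$
These identifications are compatible with restriction and with the action of $G'$. The global sections are therefore $\Hom_G(\pi,\varinjlim\cO(\tilde X/K))$. Finally, $\tilde X/K$ is a bundle of flag varieties over $\LT_K$, so the two spaces have the same functions.
\end{proof}

\subsection{Locally $F$-analytic representations}

\begin{cor}\label{cor-Fan}
Suppose $F\neq\bbQ_p$, and view $E$ as an $F$-algebra by means of an embedding $\sigma_1\neq\sigma_0$. Consider the admissible locally $F$-analytic representations of $\GL_n(F)$ over $E$ with central character $\omega$ and trivial infinitesimal character. The functor $\JL$ embeds their category exactly and fully faithfully into the admissible locally $\bbQ_p$-analytic representations of $\bD^\times$. Its essential image is closed under subquotients. In particular, it induces an injection on isomorphism classes of topologically irreducible representations.
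\end{cor}
\begin{proof}
Take $L=\bbQ_p$. The representations in question are the objects of $\Rep(G)_\omega$ on which $\frg_\sigma$ acts trivially for all $\sigma\neq\sigma_1$. They are $\sigma_0$-smooth and stable under subquotients, so Thm. \ref{thm-smooth} applies.
\end{proof}

\subsection{The group $\GL_2(F)$}

\begin{para}
Let $n=2$ and $L=F$. Then $X=\Omega$ is the complement of the orbit $\bbP^1(F)$ in $X_0=\bbP^1$. By \cite[\S\S1.3, 1.4]{Ar2}, the objects of $\cC_{X_0/G}$ supported on this orbit correspond to the admissible smooth representations of a Borel subgroup. The associated representations of $G$ are principal series representations. Combining this with Thm. \ref{thm-JL} (ii) we obtain the following.
\end{para}

\begin{cor}
Let $\pi$ be a topologically irreducible admissible locally $F$-analytic representation of $\GL_2(F)$ with a central character and trivial infinitesimal character. If $\pi$ is not a principal series representation, then $\JL(\pi)$ is a nonzero admissible locally $F$-analytic representation of the unit group of the quaternion algebra over $F$.
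\end{cor}

\end{document}
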